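# The interior and union problems for sets of uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of multiplicity for trigonometric series contains a compact set of multiplicity, and that every countable union of Borel sets of uniqueness is a set of uniqueness. This solves the classical interior and union problems. We also prove de la Vallée Poussin's uniqueness theorem with an arbitrary set of uniqueness as the exceptional set.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. For a trigonometric series $T=\sum\widehat T(n)e^{int}$, write
$$S_NT(x)=\sum_{|n|\le N}\widehat T(n)e^{inx}.$$
A set $E\subset\mathbb T$ is a *set of uniqueness*, or *U-set*, if the only series with $S_NT(x)\to0$ for all $x\notin E$ is the zero series. Otherwise it is a *set of multiplicity*, or *M-set*.

A compact set is an M-set exactly when it supports a nonzero *pseudofunction*, that is, a distribution whose Fourier coefficients tend to zero. Much of the theory rests on this correspondence. For example, Kozma and Olevskiĭ [KO] obtain almost everywhere convergent expansions that are not Fourier series from pseudofunctions with one-sided $\ell^2$ coefficients, and they determine how small the supports of these pseudofunctions can be.

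The divergence set of a series need not be compact, however, and the series may converge at many points of its support. Two problems going back to Bari [Ba1] concern this gap; see [KL], [Ke2] and [Kh2].

* **The interior problem.** Does every Borel M-set contain a compact M-set?
* **The union problem.** Is the union of two, or of countably many, Borel U-sets a U-set?

### Previous results

Bari proved that a countable union of *closed* U-sets is a U-set. Kholshchevnikova treated two *disjoint* $G_\delta$ U-sets, and Carlet and Debs treated countably many U-sets each of which is closed relative to their union. See [KL] and [Kh2] for these results. Debs and Saint Raymond [DS] solved the related category problem by proving that Borel U-sets are meagre. To my knowledge, the interior problem was open even for $G_\delta$ sets, and the union problem even for two $G_\delta$ sets.

De la Vallée Poussin proved that a series which converges to a finite integrable function outside a countable set is the Fourier series of that function. This was extended to closed exceptional U-sets by Privalov (see [Ba2, Ch. XIV]) and to certain unions of H-sets by Kholshchevnikova [Kh1].

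### New results

**Theorem A.** *For an arbitrary set $E\subset\mathbb T$ the following are equivalent.*

1. *$E$ is a U-set.*
2. *Every compact subset of $E$ is a U-set.*
3. *No nonzero pseudofunction has its support contained in $E$.*
4. *If $u$ is an integrable function on $\mathbb T$, finite outside $E$, and a trigonometric series converges to $u(x)$ at every $x\notin E$, then it is the Fourier series of $u$.*

**Theorem B.** *If $E_1,E_2,\dots$ are Borel U-sets and $E_0$ is an arbitrary U-set, then $\bigcup_{n\ge0}E_n$ is a U-set. A countable union of coanalytic U-sets is also a U-set.*

Some regularity is necessary in Theorem B, and Lebesgue measurability is not enough (§7). We do not settle the case of analytic sets. Theorem B does not reduce to Bari's theorem: there is a $G_\delta$ U-set that cannot be covered by countably many closed U-sets (§7).

Both theorems follow from approximation results in the norm $\|T\|=\sup_n|\widehat T(n)|$. The first applies to every almost everywhere convergent expansion of an integrable function, including the non-Fourier expansions discussed in [KO].

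**Theorem C.** *Suppose that $S_NT\to u$ almost everywhere, where $u\in L^1(\mathbb T)$. Put*
$$D=\{x:\ \sup_N|S_NT(x)|=\infty\}.$$
*Then $T-u$ is a norm limit of pseudofunctions supported on compact subsets of $D$.*

**Theorem D.** *Let $E$ be a Borel U-set. Every pseudofunction $T$ is a norm limit of pseudofunctions supported on compact subsets of $(\operatorname{supp}T)\setminus E$.*

### Method

Bounded symmetric partial sums at $x$ control only the part of $T$ that is even about $x$. Bounds at two points give two reflections, which make $T$ locally periodic up to a controlled error. This reduces the analytic difficulty to a lemma on sine series, which we prove by a two-dimensional lattice argument (§§3–4). Theorem C then follows by duality (§5). Theorem D is proved independently, using an infinite game and Martin's Borel determinacy theorem (§6).

The duality step, and the successive approximation that follows it, come from the proofs that the closed U-sets form a calibrated $\sigma$-ideal [KL], [DS]. The end of the proof of Theorem D is modelled on Choquet's capacitability argument.

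## 2. Preliminaries

The letter $C$ denotes absolute constants, and $C_\varphi$ denotes constants depending only on $\varphi$. Lebesgue measure is written $|\cdot|$. Sets, functions and distributions on $\mathbb T$ are also regarded as periodic objects on $\mathbb R$.

Let $PF\cong c_0(\mathbb Z)$ be the space of pseudofunctions with the norm $\|\cdot\|$. Let $A\cong\ell^1(\mathbb Z)$ be the Wiener algebra. Then $A=PF^*$ under the pairing
$$(T,f)=\sum_n\widehat T(n)\widehat f(-n).$$
For $f\in A$ and $T\in PF$, put $fT=\sum_n\widehat f(n)e^{int}T$. Then $fT\in PF$, $\|fT\|\le\|f\|_A\|T\|$, and
$$(fT,g)=(gT,f)\qquad(f,g\in A).$$

By the Cantor–Lebesgue theorem, a series that converges on a set of positive measure belongs to $PF$. We also use Rajchman's multiplication theorem [Zy, Ch. IX]:
$$S_N(\varphi T)-\varphi\,S_NT\to0\quad\text{uniformly}\qquad(T\in PF,\ \varphi\in C^\infty(\mathbb T)).\tag{1}$$
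It implies that $S_NT\to0$ outside $\operatorname{supp}T$. Hence the support of a nonzero pseudofunction is an M-set.

Write $[T]$ for the norm closure of $\{\varphi T:\varphi\in C^\infty(\mathbb T)\}$. If $R\in[T]$, then $[R]\subset[T]$ and $\operatorname{supp}R\subset\operatorname{supp}T$. This gives the following observation.

**Iteration principle.** *If $T_j\in[T_{j-1}]$ and $\|T_j-T_{j-1}\|<2^{-j}\varepsilon$ for all $j\ge1$, then $T_j$ converges to some $T_\infty\in[T_0]$ with*
$$\|T_\infty-T_0\|<\varepsilon,\qquad \operatorname{supp}T_\infty\subset\bigcap_j\operatorname{supp}T_j .$$

For a compactly supported distribution $V$ on $\mathbb R$, put
$$\|V\|_*=\sup_{\xi\in\mathbb R}|\langle V,e^{i\xi t}\rangle|.$$
For $\varphi\in C_c^\infty(\mathbb R)$, written as $\varphi(t)=\int w(\xi)e^{i\xi t}d\xi$, put $\|\varphi\|_{A(\mathbb R)}=\int|w|$. This norm is invariant under affine changes of variable. Expanding the multipliers into exponentials gives
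$$\|\varphi V\|_*\le\|\varphi\|_{A(\mathbb R)}\|V\|_*,\qquad
\|gV\|_*\le\|g\|_A\|V\|_*,\qquad
\|\varphi\cdot fT\|_*\le\|f\|_A\|\varphi T\|_*\tag{2}$$
for $g\in C^\infty(\mathbb T)$, $f\in A$ and $T\in PF$. The formula $\langle\varphi T,e^{i\xi t}\rangle=\sum_n\widehat T(n)\int\varphi(t) e^{i(n+\xi)t}dt$ gives
$$\|\varphi T\|_*\le C_\varphi\|T\|,\qquad \langle\varphi T,e^{i\xi t}\rangle\to0\quad(|\xi|\to\infty).\tag{3}$$
The Fourier transform of a distribution supported at one point is a polynomial times a character. So if $\varphi T$, or $T$ itself, is supported at one point, it is zero.

## 3. A lemma on sine series

**Lemma 1.** *Let $P=\sum_{k\ge1}p_k\sin kt$ with $p_k\to0$. Let $Z\subset\mathbb R$ be nonempty and compact, and suppose that*
$$|p_k\sin kz|\le1\qquad(k\ge1,\ z\in Z).$$
*Then there is $g\in C^\infty(\mathbb T)$ with $0\le g\le1$ and $g=1$ near $Z$, such that $\|g\|_A\le C$ and $\|gP\|\le C$.*

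The constants do not depend on $\|P\|$.

*Proof.* Since $p_k\to0$, there is a compact neighbourhood $Y$ of $Z$ on which $|p_k\sin kz|\le2$ for all $k$. Define
$$\rho(k)=\max_{z\in Y}\operatorname{dist}(kz/\pi,\mathbb Z)\qquad(k\in\mathbb Z).$$
This function is even and subadditive. Since $Y$ contains an interval, $\rho(k)>0$ for $k\ne0$, and $\rho(k)=1/2$ for large $|k|$. In particular, $\rho$ takes only finitely many values. The inequality $|\sin\pi y|\ge2\operatorname{dist}(y,\mathbb Z)$ gives
$$|p_k|\le1/\rho(k).\tag{4}$$
If $\rho(k)\ge1/16$ for all $k\ne0$, take $g=1$. Otherwise choose $a\ge1$ minimizing $\rho$ on $\mathbb Z\setminus\{0\}$, and put $\varepsilon=\rho(a)<1/16$.

**Step 1: the first cutoff.** Fix a smooth $\theta$ with $0\le\theta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$g_a(t)=\sum_{m\in\mathbb Z}\theta\Big(\frac{at/\pi-m}{\varepsilon}\Big).$$
Then $0\le g_a\le1$, $g_a=1$ on $Y$, and $\int_{\mathbb T}g_a\le C\varepsilon$. Moreover,
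$$g_a(t)=\sum_{j\in\mathbb Z}\gamma_a(j)e^{2ijat},\qquad|\gamma_a(j)|\le\frac{C\varepsilon}{1+\varepsilon^2j^2},\tag{5}$$
so $\|g_a\|_A\le C$.

Let $\Lambda=\{ja:\ j\in\mathbb Z,\ |j|\varepsilon\le1/4\}$. For $ja\in\Lambda$ we have $\rho(ja)=|j|\varepsilon$. Split $P=P_1+P_2$, where
$$P_1=\sum_{1\le j\le1/(4\varepsilon)}p_{ja}\sin jat .$$
On $\operatorname{supp}g_a$ we have $|\sin jat|\le2\pi j\varepsilon$. By (4), each term of $P_1$ has modulus at most $2\pi$ there, so $|P_1|\le C/\varepsilon$ there. Consequently
$$\|g_aP_1\|\le\int_{\mathbb T}|g_aP_1|\le C.\tag{6}$$

Choose $b$ minimizing $\rho$ on $\mathbb Z\setminus\Lambda$, and put $\sigma=\rho(b)\ge\varepsilon$. Since $\widehat{P_2}$ vanishes on $\Lambda$,
$$|\widehat{P_2}(k)|\le\frac{2}{\sigma+\rho(k)}\qquad(k\in\mathbb Z).\tag{7}$$
If $\sigma\ge1/16$, then $\|P_2\|\le C$ and $g=g_a$ works.

Assume from now on that $\sigma<1/16$. Define $g_b$ in the same way as $g_a$, with $(b,\sigma)$ in place of $(a,\varepsilon)$, and take $g=g_ag_b$. By (6), it remains only to bound $\|g_ag_bP_2\|$.

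**Step 2: independence of $a$ and $b$.** We claim that, for integers $j,l$,
$$\rho(ja+lb)\ge\tfrac15(|j|\varepsilon+|l|\sigma)\qquad\text{whenever }|j|\varepsilon+|l|\sigma\le\tfrac12.\tag{8}$$
For $z\in Y$, let $\alpha(z)$ be $az/\pi$ minus its nearest integer, and define $\beta(z)$ similarly from $bz/\pi$. In the supremum norm on $Y$, $\|\alpha\|_\infty=\varepsilon$ and $\|\beta\|_\infty=\sigma$.

First, $\|\beta+j\alpha\|_\infty\ge\sigma$ for every integer $j$. Otherwise $|j|\varepsilon<2\sigma$ and $\rho(b+ja)<\sigma$. By the choice of $b$, we would have $b+ja=ma\in\Lambda$ with $|m|\varepsilon<\sigma$. Then $b=(m-j)a$ and $|m-j|\varepsilon<3\sigma<1/4$, contradicting $b\notin\Lambda$.

Rounding a real number $y$ to its nearest integer, we get $\|\beta+y\alpha\|_\infty\ge\sigma-\varepsilon/2\ge\sigma/2$. Thus $r=\|j\alpha+l\beta\|_\infty$ satisfies
$$|l|\sigma\le2r,\qquad |j|\varepsilon\le r+|l|\sigma\le3r.$$
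Under the restriction in (8) we have $\rho(ja+lb)=r$. This proves (8).

**Step 3: averaging.** Fix $n\in\mathbb Z$ and write $k(j,l)=n-2ja-2lb$. Then
$$\widehat{g_ag_bP_2}(n)=\sum_{j,l}\gamma_a(j)\gamma_b(l)\,\widehat{P_2}(k(j,l)).\tag{9}$$
Partition $\mathbb Z^2$ into the rectangles
$$\mathcal R_{\mu\nu}=\{(j,l):\ \mu\le8\varepsilon j<\mu+1,\ \ \nu\le8\sigma l<\nu+1\},\qquad\mu,\nu\in\mathbb Z.$$
In a given rectangle choose $(j_0,l_0)$ minimizing $\rho(k(j,l))$. For every $(j,l)$ in that rectangle, subadditivity and (8) give
$$2\rho(k(j,l))\ge\rho\big(2(j-j_0)a+2(l-l_0)b\big)\ge\tfrac25\big(\varepsilon|j-j_0|+\sigma|l-l_0|\big).$$
By (7) and $\sigma\ge\varepsilon$,
$$|\widehat{P_2}(k(j,l))|\le\frac{10}{\sigma+\varepsilon|j-j_0|+\sigma|l-l_0|}
\le\frac{10}{\sqrt{\varepsilon(1+|j-j_0|)}\,\sqrt{\sigma(1+|l-l_0|)}}.$$
The sum of the right side over the rectangle is at most $C/(\varepsilon\sigma)$. On $\mathcal R_{\mu\nu}$, (5) gives
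$$|\gamma_a(j)\gamma_b(l)|\le\frac{C\varepsilon\sigma}{(1+\mu^2)(1+\nu^2)}.$$
Summing over $\mu$ and $\nu$ bounds (9) by an absolute constant. ∎

## 4. Cutting off where the partial sums are bounded

**Proposition 2.** *Let $T\in PF$ and $B>0$. Let $L\subset\mathbb R$ be a compact set whose convex hull $I$ has positive length. Suppose that $|S_NT(x)|\le B$ for all $x\in L$ and $N\ge0$.*

*Then there is $G\in C_c^\infty(\mathbb R)$, supported in the concentric interval $3I$, with $0\le G\le1$, $G=1$ near $L$, and*
$$\|GT\|_*\le CB|I|.$$
*If $|L|\ge|I|/2$, one can take $G=1$ near all of $I$.*

*Proof.* We may assume $B=1$. Write $I=[x_0,x_0+\pi h]$ and rescale:
$$X(s)=T(x_0+hs)=\sum_n\widehat T(n)e^{inx_0}e^{inhs},\qquad Z=(L-x_0)/h.$$
Thus $\{0,\pi\}\subset Z\subset[0,\pi]$. For a distribution $Y$, let $Y^z(s)=Y(2z-s)$ be its reflection in $z$.

For the distributions in this proof, write $Y\sim Y'$ if
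$$\|\varphi(Y-Y')\|_*\le C_\varphi\qquad\text{for every }\varphi\in C_c^\infty(\mathbb R),$$
with constants independent of $T$, $L$ and $z$. This relation is preserved by addition, by fixed translations, and by multiplication by fixed smooth functions. It is also preserved by reflection in any $z\in[0,\pi]$. Indeed, if $\varphi_1\in C_c^\infty(\mathbb R)$ equals $1$ on the supports of all the functions $\varphi^z$, then (2) gives
$$\|\varphi Y^z\|_*=\|\varphi^zY\|_*\le\|\varphi\|_{A(\mathbb R)}\|\varphi_1Y\|_* .$$

**Step 1: the even parts.** We show that
$$X+X^z\sim0\qquad(z\in Z).\tag{10}$$
Put $x=x_0+hz\in L$. For $\varphi\in C_c^\infty(\mathbb R)$ and $\xi\in\mathbb R$, define the even Schwartz function
$$\Psi(\lambda)=2\int\varphi(s)e^{i\xi s}\cos\big(\lambda(s-z)\big)\,ds.$$
Summation by parts gives
$$\langle X+X^z,\varphi e^{i\xi s}\rangle=\sum_n\widehat T(n)e^{inx}\Psi(hn)
=\sum_{N\ge0}S_NT(x)\big(\Psi(hN)-\Psi(hN+h)\big).$$
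The modulus of this sum is at most $\int_0^\infty|\Psi'|$. Put $w(\lambda)=\int(s-z)\varphi(s)e^{i\lambda s}ds$. Then $|\Psi'(\lambda)|\le|w(\xi+\lambda)|+|w(\xi-\lambda)|$, so
$$\int_0^\infty|\Psi'|\le\int_{\mathbb R}|w|\le C_\varphi .$$
This proves (10).

**Step 2: periodization.** Applying (10) with $z=0$ and $z=\pi$ gives $X(-s)\sim X(2\pi-s)$. Hence $X(s+2\pi j)\sim X(s)$ for each fixed integer $j$. Also, the odd part $X_{\rm o}=\frac12(X-X^0)$ satisfies $X_{\rm o}\sim X$.

Fix an even $\chi\in C_c^\infty(\mathbb R)$ with $\sum_j\chi(s+2\pi j)=1$, and put
$$P(s)=\sum_j\chi(s+2\pi j)X_{\rm o}(s+2\pi j).$$
This distribution is odd and $2\pi$-periodic. Its coefficients $\widehat P(k)=\frac1{2\pi}\langle\chi X_{\rm o},e^{-iks}\rangle$ tend to zero by (3). So $P=\sum_{k\ge1}p_k\sin ks$ with $p_k\to0$. The sum
$$P(s)-X(s)=\sum_j\chi(s+2\pi j)\big(X_{\rm o}(s+2\pi j)-X(s)\big)$$
is locally finite, and therefore $P\sim X$. By (10), for $z\in Z$,
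$$2\sum_{k\ge1}p_k\sin kz\,\cos k(s-z)=P+P^z\sim0.$$
Testing against $\chi(s)e^{-iks}$ gives an absolute constant $C_0$ such that
$$|p_k\sin kz|\le C_0\qquad(k\ge1,\ z\in Z).\tag{11}$$

**Step 3: the cutoff.** Let $g$ be given by Lemma 1 for $P/C_0$ and $Z$. Fix a smooth $\eta$ supported in $(-\pi,2\pi)$, with $0\le\eta\le1$ and $\eta=1$ near $[0,\pi]$. By (2) and (3),
$$\|\eta gX\|_*\le\|\eta gP\|_*+\|g\|_A\|\eta(X-P)\|_*\le C.$$
The function $G(t)=(\eta g)((t-x_0)/h)$ has the required properties, since $\|GT\|_*=h\|\eta gX\|_*$.

Finally, suppose that $|Z|\ge\pi/2$. For each $k\ge1$, the set $\{z\in[0,\pi]:|\sin kz|<1/2\}$ has measure $\pi/3$. So (11) gives $|p_k|\le2C_0$ for all $k$, and we can take $g=1$. ∎

## 5. Proofs of Theorems C and A

**Proposition 3.** *Let $T\in PF$, and suppose that $S_NT\to u$ almost everywhere, with $u\in L^1(\mathbb T)$. Put $R=T-u$. Let $F\subset\mathbb T$ be a closed set on which the sums $S_NT$ are uniformly bounded. Then $R$ belongs to the norm closure of*
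$$\{\varphi R:\ \varphi\in C^\infty(\mathbb T),\ \operatorname{supp}\varphi\cap F=\varnothing\}.$$

*Proof.* Let $f\in A$, with $\|f\|_A\le1$, annihilate this subspace. Then the pseudofunction $Q=fR$ is supported in $F$. We shall show that $Q=0$. This gives $(R,f)=\widehat Q(0)=0$, and the proposition follows from the Hahn–Banach theorem.

Fix a smooth $\psi\ge0$ supported in $[-1,1]$ with integral $1$. Put $\psi_\delta(t)=\delta^{-1}\psi(t/\delta)$, and define
$$V_{x,\delta}=\psi_\delta(x-\cdot)\,Q,\qquad Q_\delta(x)=(Q*\psi_\delta)(x)=\langle V_{x,\delta},1\rangle.$$
If $G\in C_c^\infty(\mathbb R)$ equals $1$ near $\operatorname{supp}V_{x,\delta}$, then $V_{x,\delta}=\psi_\delta(x-\cdot)\,G\cdot fR$. Hence (2) gives
$$|Q_\delta(x)|\le C\delta^{-1}\|GR\|_* .\tag{12}$$

**Step 1: $Q$ is an integrable function.** Let $B>0$ bound the partial sums on $F$. The distribution $V_{x,\delta}$ is supported in $L=F\cap[x-\delta,x+\delta]$. If $L$ has at most one point, then $V_{x,\delta}=0$. Otherwise apply (12) with the function $G$ that Proposition 2 gives for $T$ and $L$. Since $\|Gu\|_*\le\int|Gu|$, in both cases
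$$|Q_\delta(x)|\le C\Big(B+\frac1\delta\int_{x-3\delta}^{x+3\delta}|u|\Big).$$
Integrating against a smooth periodic $\varphi$ and letting $\delta\to0$, we obtain
$$|(Q,\varphi)|\le C\int_{\mathbb T}(B+|u|)\,|\varphi|.$$
Thus $Q$ is an absolutely continuous measure, that is, $Q\in L^1(\mathbb T)$.

**Step 2: $Q=0$ almost everywhere.** By the theorems of Egorov and Lebesgue, almost every $x$ has both of the following properties:

* $x$ is a Lebesgue point of $Q$ and of $u$;
* $x$ belongs to, and is a density point of, a closed set $H$ on which $S_NT\to u$ uniformly.

Fix such an $x$ and let $\varepsilon>0$. Choose $m$ so that $|S_NT-u|\le\varepsilon$ on $H$ for all $N\ge m$. All partial sums of $T'=T-S_mT$ are then bounded by $2\varepsilon$ on $H$.

For small $\delta$, the set $L=H\cap[x-2\delta,x+2\delta]$ has measure greater than $3\delta$. Its convex hull $I$ therefore contains $[x-\delta,x+\delta]$, and $|L|\ge|I|/2$. Apply the last assertion of Proposition 2 to $T'$ and $L$. Since $R=T'+(S_mT-u)$, inequality (12) gives
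$$|Q_\delta(x)|\le C\Big(\varepsilon+\frac1\delta\int_{x-6\delta}^{x+6\delta}|S_mT-u|\Big).$$
Letting $\delta\to0$, we get
$$|Q(x)|\le C\big(\varepsilon+|S_mT(x)-u(x)|\big)\le 2C\varepsilon.$$
Hence $Q(x)=0$. ∎

**Proof of Theorem C.** By the Cantor–Lebesgue theorem, $T\in PF$. Put $R=T-u$ and fix $\varepsilon>0$. The sets
$$F_j=\{x:\ \sup_N|S_NT(x)|\le j\}$$
are closed, and their union is $\mathbb T\setminus D$.

We construct smooth functions $\Phi_j$, starting from $\Phi_0=1$. By (1), the partial sums of $\Phi_{j-1}T$ are uniformly bounded on $F_j$ and converge almost everywhere to $\Phi_{j-1}u$. Proposition 3 therefore gives a smooth $\varphi_j$, vanishing near $F_j$, such that $\Phi_j=\varphi_j\Phi_{j-1}$ satisfies
$$\|\Phi_jR-\Phi_{j-1}R\|<2^{-j}\varepsilon.$$
By the iteration principle, $\Phi_jR$ converges to a pseudofunction within $\varepsilon$ of $R$ whose support misses every $F_j$. That support is a compact subset of $D$. ∎

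**Proof of Theorem A.** The implications $4\Rightarrow1\Rightarrow2$ are immediate. The implication $2\Rightarrow3$ holds because the support of a nonzero pseudofunction is an M-set.

Assume condition 3, and let $T$ converge to $u$ outside $E$ as in condition 4. The set where $T$ does not converge to $u$ is a measurable subset of $E$. It has measure zero: otherwise it would contain a compact set $K$ of positive measure, and the pseudofunction $1_K$ would contradict condition 3.

Theorem C now applies, and $D\subset E$. By condition 3, all the approximating pseudofunctions in Theorem C are zero. Hence $T=u$ as distributions. ∎

## 6. Proofs of Theorems D and B

We use Martin's theorem [Ma] in the form stated in [Ke1, Theorem 20.5].

> Consider an infinite two-player game of perfect information, with moves in an arbitrary set, in which every position has a legal move. Give the space of plays the topology induced by the product of the discrete topologies. If the winning set is Borel, then one of the players has a winning strategy.

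**Proof of Theorem D.** Fix $\varepsilon>0$. We prove the slightly stronger statement that there is an $R$ with
$$R\in[T],\qquad\|R-T\|<\varepsilon,\qquad\operatorname{supp}R\cap E=\varnothing.\tag{13}$$

**Reduction.** Let $x\in\mathbb T$. If $f\in A$ annihilates every $\varphi T$ with $\varphi$ smooth and vanishing near $x$, then $fT$ is supported at $x$. So $fT=0$ and $(T,f)=0$. By the Hahn–Banach theorem, $T$ is a norm limit of such products $\varphi T$.

Apply this successively at the points of a countable dense set. The iteration principle shows that $T$ is a norm limit of elements of $[T]$ with nowhere dense support. We may therefore assume that $K=\operatorname{supp}T$ is nonempty and totally disconnected.

Put $M=[T]$. For a relatively clopen set $\Delta\subset K$ and $R\in M$, define $1_\Delta R=\varphi R$, where $\varphi$ is smooth, equals $1$ near $\Delta$, and vanishes near $K\setminus\Delta$. This does not depend on $\varphi$ and defines a bounded projection on $M$.

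Choose finite partitions $\mathcal P_n$ of $K$ into nonempty relatively clopen cells. We require that $\mathcal P_0=\{K\}$, that $\mathcal P_{n+1}$ refines $\mathcal P_n$, and that the maximal diameter of the cells tends to zero.

**The game.** The players are called Remover and Selector. Start with
$$(\Delta_0,T_0,\varepsilon_0)=(K,T,\varepsilon/2).$$
Round $n\ge0$ consists of two moves.

* Remover chooses $R_n\in1_{\Delta_n}M$ with $\|R_n-T_n\|<\varepsilon_n$.
* Selector chooses a cell $\Delta_{n+1}\in\mathcal P_{n+1}$ contained in $\Delta_n$, and a number $\varepsilon_{n+1}>0$. We then set $T_{n+1}=1_{\Delta_{n+1}}R_n$.

Legal moves always exist, since Remover may play $R_n=T_n$. Selector wins if every $R_n$ is nonzero and the unique point of $\bigcap_n\Delta_n$ lies in $E$. Otherwise Remover wins.

The first condition defines a closed set of plays, and the point depends continuously on the play. The winning set is thus Borel, so one of the players has a winning strategy.

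**Case 1: Remover has a winning strategy.** We construct an $R$ satisfying (13). Let Selector always choose
$$\varepsilon_n=2^{-n-1}\varepsilon/\#\mathcal P_n .$$
Each $\Delta\in\mathcal P_n$ determines a chain $\Delta_0\supset\dots\supset\Delta_n=\Delta$, and hence determines the moves $R_0,\dots,R_n$ of Remover's strategy. Put $R_\Delta=0$ if one of these moves is zero, and $R_\Delta=R_n$ otherwise. Whenever $\Delta'\in\mathcal P_{n+1}$ is contained in $\Delta$,
$$\|R_{\Delta'}-1_{\Delta'}R_\Delta\|<\varepsilon_{n+1}.$$
The sums $H_n=\sum_{\Delta\in\mathcal P_n}R_\Delta$ therefore satisfy
$$\|H_0-T\|<\varepsilon/2,\qquad\|H_n-H_{n-1}\|<2^{-n-1}\varepsilon\quad(n\ge1).$$
They converge to some $R\in M$ with $\|R-T\|<\varepsilon$.

Let $x\in E\cap K$, and let Selector choose the cells containing $x$. Remover wins this play, so $R_\Delta=0$ for some cell $\Delta\ni x$. From that level on, every $H_n$ is supported in the closed set $K\setminus\Delta$. Thus $x\notin\operatorname{supp}R$, which proves (13).

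**Case 2: Selector has a winning strategy.** We construct a nonzero pseudofunction supported in $E$. Since $E$ is a U-set, this rules out the present case.

Consider the tree of finite positions, consistent with Selector's strategy, at which Remover is to move. Let $o$ be its root. Write $q\succ p$ if $q$ is obtained from $p$ by one more round. A position $p$ has current data $(\Delta_p,T_p,\varepsilon_p)$. Define the open sets
$$V_p=\{R\in M:\ \|1_{\Delta_p}R-T_p\|<\varepsilon_p\}.$$
They satisfy
$$T\in V_o,\qquad V_p\cap\ker1_{\Delta_p}=\varnothing,\qquad V_p\subset\bigcup_{q\succ p}V_q.\tag{14}$$
The second assertion holds because otherwise Remover could play $0$ and win. For the third, let $R\in V_p$ and let Remover play $1_{\Delta_p}R$. The resulting position $q$ has $T_q=1_{\Delta_q}R$, so $R\in V_q$.

*From open sets to subspaces.* Call a family $(W_p)$ of closed linear subspaces of $M$ *admissible* if
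$$\ker1_{\Delta_p}\subset W_p,\qquad W_p\cap V_p=\varnothing,\qquad W_p\subset W_q\ \text{ for }q\succ p.$$
The family of kernels is admissible. Order the admissible families by inclusion in each coordinate. A chain has an upper bound, obtained by taking the closure of the union in each coordinate. This closure still misses $V_p$ because $V_p$ is open. By Zorn's lemma there is a maximal admissible family $(W_p)$.

Put $W_p'=\bigcap_{q\succ p}W_q$. Then $W_p\subset W_p'\subset W_q\subset W_q'$ for $q\succ p$, and $W_p'\cap V_p=\varnothing$ by the last part of (14). So $(W_p')$ is admissible, and maximality gives
$$W_p=\bigcap_{q\succ p}W_q.\tag{15}$$

*Duality.* Let $W_p^\perp\subset A$ be the annihilator of $W_p$, and put
$$N_p=\{fT:\ f\in W_p^\perp\}\subset PF.$$
These subspaces have three properties.

(a) *Every element of $N_p$ is supported in $\Delta_p$.* If $\varphi$ is smooth and vanishes near $\Delta_p$, then $\varphi T\in\ker1_{\Delta_p}\subset W_p$. Hence $(fT,\varphi)=(\varphi T,f)=0$ for $f\in W_p^\perp$.

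(b) *$N_o\ne\{0\}$.* Since $T\in V_o$, we have $T\notin W_o$. So some $f\in W_o^\perp$ has $(T,f)\ne0$, and then $fT\ne0$.

(c) *$N_p$ lies in the closed linear span of $\bigcup_{q\succ p}N_q$.* Suppose that $g\in A$ annihilates every $N_q$ with $q\succ p$. Then $(gT,f)=0$ for all $f\in W_q^\perp$, so $gT\in W_q$. By (15), $gT\in W_p$, so $g$ annihilates $N_p$. Now apply the Hahn–Banach theorem.

*Extracting a compact set.* Choose a nonzero $Q_o\in N_o$ and put $\mathcal F_0=\{o\}$. Suppose that we have a finite set $\mathcal F_n$ of positions at level $n$, with elements $Q_p\in N_p$ for $p\in\mathcal F_n$. By (c), there are a finite set $\mathcal F_{n+1}$ of successors of these positions, and elements $Q_q\in N_q$, such that
$$\Big\|\sum_{q\in\mathcal F_{n+1}}Q_q-\sum_{p\in\mathcal F_n}Q_p\Big\|<2^{-n-2}\|Q_o\|.$$
The sums converge to a pseudofunction $Q$ with $\|Q-Q_o\|\le\|Q_o\|/2$, so $Q\ne0$. The compact sets $K_n=\bigcup_{p\in\mathcal F_n}\Delta_p$ decrease, and (a) gives $\operatorname{supp}Q\subset\bigcap_nK_n$.

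Let $x\in\bigcap_nK_n$. The positions $p\in\bigcup_n\mathcal F_n$ with $x\in\Delta_p$ form an infinite, finitely branching tree. By König's lemma it has an infinite branch. This branch is a play consistent with Selector's winning strategy, and its cells shrink to $x$. Hence $x\in E$.

Thus $\operatorname{supp}Q\subset E$, which is the desired contradiction. ∎

**Proof of Theorem B.** Suppose that $\bigcup_{n\ge0}E_n$ is an M-set. By Theorem A, it contains the support of a nonzero pseudofunction $T_0$. Using (13), choose successively $T_n\in[T_{n-1}]$ with
$$\|T_n-T_{n-1}\|<2^{-n}\|T_0\|,\qquad\operatorname{supp}T_n\cap E_n=\varnothing\qquad(n\ge1).$$
By the iteration principle, the limit is a nonzero pseudofunction supported in
$$(\operatorname{supp}T_0)\setminus\bigcup_{n\ge1}E_n\subset E_0.$$
This is impossible because $E_0$ is a U-set.

Now let the $E_n$ be coanalytic U-sets, and let $K\subset\bigcup_nE_n$ be compact. The analytic sets $K\setminus E_n$ have empty intersection. By Novikov's separation theorem [Ke1, Theorem 28.5], there are Borel sets $B_n\supset K\setminus E_n$ with empty intersection. The sets $K\setminus B_n\subset E_n$ are Borel U-sets and cover $K$. By the first part, $K$ is a U-set. Theorem A now shows that $\bigcup_nE_n$ is a U-set. ∎

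## 7. Two complements

**Measurability is not enough in Theorem B.** This is classical. A Bernstein set and its complement have only countable compact subsets, so both are U-sets. Intersect them with Menshov's compact M-set of measure zero. The result is two Lebesgue null U-sets whose union is an M-set.

**Theorem B does not reduce to the closed case.** Helson M-sets are known to yield $G_\delta$ sets that contain no compact M-set and yet cannot be covered by countably many closed U-sets [DS], [KL]. Theorem A shows that these sets are U-sets. We recall the short construction.

**Corollary 4.** *There is a $G_\delta$ U-set that is not contained in any countable union of closed U-sets.*

*Proof.* A compact set $K$ is a *Helson set* if every continuous function on $K$ extends to a function in $A$. By Helson's theorem, such a set supports no nonzero measure belonging to $PF$. By Körner's theorem [Kö], there is a nonzero $T\in PF$ whose support $K$ is a Helson set. Both results are also presented in [KL].

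Let $\{x_j\}$ be dense in $K$, and let $\mathcal I=\{f\in A:f|_K=0\}$. The Wiener–Ditkin theorem says that if $f\in A$ and $f(x)=0$, then $f$ is a limit in $A$ of products $\varphi f$, where $\varphi\in A$ vanishes near $x$. Apply it successively at the points $x_j$, with summable errors. This produces a dense sequence $(f_m)$ in $\mathcal I$ such that each $f_m$ vanishes on an open set $O_m$ containing all the $x_j$. Put
$$E=K\cap\bigcap_mO_m .$$
This is a dense $G_\delta$ subset of $K$.

A pseudofunction supported in $E$ annihilates every $f_m$, and hence annihilates $\mathcal I$. Since $A/\mathcal I\cong C(K)$, it is a measure on $K$, so it is zero by Helson's theorem. By Theorem A, $E$ is a U-set.

If countably many closed sets cover $E$, then by Baire's theorem one of them contains a nonempty relatively open subset of $K$. It therefore supports a nonzero pseudofunction $\varphi T$, and so it is an M-set. ∎
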